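# Poisson limits for attractive spin systems and the cutoff profile of the stochastic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deshayes and Rolla showed that the last infected regions of the subcritical contact process form a marked Poisson process. We prove the corresponding theorem for all exponentially ergodic attractive spin systems on $\mathbb Z^d$ that satisfy an irreducibility condition, without duality or a small parameter. We then study Glauber dynamics for the Ising model, in every dimension and whenever $\beta<\beta_c$ or $h\ne0$. The bottom of its spectrum is a single one-particle band. On the torus, its total variation distance from equilibrium converges inside the cutoff window to the profile $\operatorname{erf}(ce^{-\alpha w})$. We also determine this distance for every initial state.

## 1. Introduction

### Setting

Let $d\ge1$ and $\Omega=\{0,1\}^{\mathbb Z^d}$. Write $|x|$ for the sup norm, $\Lambda_r=\{x:|x|\le r\}$, $(\tau_x\sigma)(y)=\sigma(x+y)$ and $s_x(\sigma)=\sigma(x)$. Let $\sigma^0,\sigma^1$ denote $\sigma$ with the spin at the origin set to $0$ or $1$.

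An *attractive system* is given by finitely many increasing functions $F_j:\Omega\to\{0,1\}$, depending only on the spins in $\Lambda_R$, each with a positive rate. Every site $x$ has an independent Poisson clock for each $j$. When it rings, $\sigma(x)$ is *updated* to $F_j(\tau_x\sigma)$.

Let $X_t^\sigma$ be the process started from $\sigma$, with the same clocks for all $\sigma$. The set of sites that still depend on the initial state, and its density, are
$$D_t=\{x:X_t^{\mathbf 1}(x)\ne X_t^{\mathbf 0}(x)\},\qquad m(t)=\mathbb P(0\in D_t).$$
We assume exponential ergodicity and irreducibility:

* **(E)** $m(t)\le Ce^{-ct}$ for some $C,c>0$.
* **(I)** For all $t,r>0$ and $\sigma,\zeta\in\Omega$, with positive probability $X_t^{\sigma^0}\le\zeta^0$ and $X_t^{\sigma^1}\ge\zeta^1$ on $\Lambda_r$.

By (E) there is a unique invariant law $\pi$. Put $m_+(t)=\mathbb EX_t^{\mathbf 1}(0)-\pi(s_0)$ and $m_-(t)=\pi(s_0)-\mathbb EX_t^{\mathbf 0}(0)$.

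**Examples.**

1. For the subcritical contact process, $D_t$ is the infected set and (E) is proved in [BG]. For (I), let all sites of $\Lambda_r\setminus\{0\}$ recover and then infect them from the origin, with no other update in $\Lambda_r$.
2. Condition (I) holds whenever both constant functions are among the $F_j$: overwrite $\Lambda_r\setminus\{0\}$ with $\zeta$. Reversibility is not needed.
3. The *stochastic Ising model* is the heat-bath dynamics. At rate one, $\sigma(x)$ is updated to $1\{U\le p(\tau_x\sigma)\}$, where $U$ is uniform on $[0,1]$ and
$$p(\sigma)=\tfrac12+\tfrac12\tanh\Big(h+\beta\sum_{y\sim0}(2\sigma(y)-1)\Big).$$
We always assume $\beta>0$, and either $\beta<\beta_c(d)$ or $h\neq0$. Exponential weak spatial mixing holds throughout this region (see [CD, O]), and it implies (E) by [MO, Theorem 3.1]. Example 2 gives (I).

We also run these dynamics on the torus $(\mathbb Z/n\mathbb Z)^d$, which has $N=n^d$ sites. The Ising measure on the torus is $\pi_n$.

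### Results

Let $\mathcal Z$ be the family of finite subsets of $\mathbb Z^d$ whose lexicographically first point is $0$.

**Theorem 1 (scaling limit).** *Assume (E) and (I). There are constants $\alpha,A,\rho\in(0,\infty)$ and a probability measure $\nu$ on $\mathcal Z$ with the following properties.*

*(a) $m(t)=Ae^{-\alpha t}(1+O(e^{-ct}))$ for some $c>0$. The limits $A_\pm=\lim e^{\alpha t}m_\pm(t)$ exist, and $A_++A_-=A$.*

*(b) Let $1\ll L_t\ll e^{\alpha t/d}$. Split $D_t$ into clusters by joining points at distance at most $L_t$, and write each finite cluster as $x+\zeta$ with $\zeta\in\mathcal Z$. The points $(e^{-\alpha t/d}x,\zeta)$ converge in law to a Poisson process of intensity $\rho\,dx\otimes\nu$.*

*(c) On the torus, the coupling time $\mathcal T_n=\inf\{t:D_t=\emptyset\}$ satisfies*
$$\mathbb P(\alpha\mathcal T_n-\log N\le w)\to\exp(-\rho e^{-w}),$$
*and all moments of $\alpha\mathcal T_n-\log N$ converge.*

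For the Ising model on $\mathbb Z^d$, let $H\geq0$ be minus the generator on $L^2(\pi)$. Let $\mathcal H$ be the subspace of mean-zero functions, and $\mathcal H_\varepsilon\subset\mathcal H$ the spectral subspace of $H$ for $[0,\alpha+\varepsilon]$. Write $dk$ for Lebesgue measure divided by $(2\pi)^d$.

**Theorem 2 (one-particle band).** *For the stochastic Ising model there are real-analytic functions $\alpha(k)$ and $Z(k)>0$, defined near $0\in\mathbb R^d$, with $\alpha(0)=\alpha$ and $\alpha(k)\ge\alpha+c|k|^2$, such that the following holds. For small $\varepsilon>0$ there is a unitary map*
$$\mathcal H_\varepsilon\to L^2\big(\{k:\alpha(k)\le\alpha+\varepsilon\},\,Z(k)\,dk\big)$$
*which turns $H$ into multiplication by $\alpha(k)$ and sends the projection of $s_x$ to $e^{-ik\cdot x}$.*

*In particular $\alpha$ is the spectral gap, and the stationary process has Ornstein–Zernike decay: for some $C_*>0$ and each fixed $x$,*
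$$\operatorname{Cov}(X_0(0),X_t(x))\sim C_*\,t^{-d/2}e^{-\alpha t}.$$

The main result is the following.

**Theorem 3 (cutoff profile).** *Consider the stochastic Ising model on the torus. Fix $w\in\mathbb R$, let $t=\frac{\log N}{2\alpha}+w$, and put $M_\sigma(x)=\mathbb EX_t^\sigma(x)-\pi_n(s_x)$. Uniformly in the initial state $\sigma$,*
$$\|\mathcal L(X_t^\sigma)-\pi_n\|_{\rm TV}=\operatorname{erf}\left(\frac{\|M_\sigma\|_{\ell^2}}{\sqrt{8Z(0)}}\right)+o(1).$$
*Consequently,*
$$\max_\sigma\|\mathcal L(X_t^\sigma)-\pi_n\|_{\rm TV}\longrightarrow\operatorname{erf}\left(\frac{\max(A_+,A_-)}{\sqrt{8Z(0)}}\,e^{-\alpha w}\right),$$
*and one of the two constant initial states attains this limit.*

This determines the mixing time, at every precision, up to $o(1)$. The constants are not explicit in general. Nothing is claimed for $h=0$, $\beta\ge\beta_c$.

### Previous work

Theorem 1(b) for the contact process is the theorem of Deshayes and Rolla [DR], which builds on [AEGR, SS]. Those proofs use additivity and open paths, which general attractive systems lack.

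For the Ising model, Lubetzky and Sly proved cutoff under strong spatial mixing [LS1]. They then proved cutoff with an $O(1)$ window for all $\beta<\beta_c$, and for large $\beta$ with $h\ne0$ [LS2]. They located the window at the time when the magnetization equals $N^{-1/2}$. Sly and Yang [SY] recently obtained an $O(1)$ window for the Potts model at small $\beta$, and they review the curvature criteria of Pedrotti and Salez, which also give bounded windows. These results do not determine the distance inside the window. The profile at $\beta=0$ is due to Diaconis, Graham and Morrison [DGM]. To our knowledge it was not known on the lattice for any $\beta>0$.

One-particle subspaces were constructed for sufficiently small $\beta$ by Minlos [Mi], and for $d=1$ in [MT]. Holley [Ho] identified the logarithmic decay rate of the magnetization with the spectral gap. The Gumbel law for the Ising coupling time at $\beta<\beta_c$ was conjectured by Collevecchio, Elçi, Garoni and Weigel [CEGW, Conjecture 7.1(iv)].

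### Method

The influence of one initial spin decays like $e^{-\alpha t}$. The joint influence of two distant spins decays like $e^{-2\alpha t}$, because it is carried by independent clocks. We turn this observation into a Lasota–Yorke inequality for an operator acting on gradients. The operator is then quasi-compact, however small $\alpha$ is.

We borrow summation over translates from [SS], the sparse update support from [LS1], and telescoping from path coupling.

## 2. Preliminaries

The constants $C,c>0$ may change from line to line.

**Cones.** A *chain* from $x$ to $y$ is a sequence $x=x_0,\dots,x_j=y$, with $j\ge0$ and $|x_i-x_{i-1}|\le R$, such that $x_1,\dots,x_j$ are updated at increasing times in $(0,t]$. The forward cone $K_t(x)$ consists of the endpoints of chains from $x$. The backward cone $K_t^*(y)$ consists of the starting points of chains to $y$.

The expected number of $j$-step chains from or to a given site is $(Ct)^j/j!$. Hence
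$$\mathbb P\big(K_t(0)\cup K_t^*(0)\not\subset\Lambda_r\big)\le Ce^{Ct-cr}.\tag{1}$$
Changing the initial spin at $x$ changes $X_t$ only on the set
$$I_t(x)=K_t(x)\cap D_t.$$

The event $K_t^*(y)\subset y+\Lambda_r$ depends only on the clocks in $y+\Lambda_r$. On this event, $X_t^\sigma(y)$ is a function of the clocks and initial spins there. So, up to an error $Ce^{Ct-cr}$ per site, sets at mutual distance greater than $2r$ evolve independently, and the torus is locally indistinguishable from $\mathbb Z^d$. We call this *localization*.

Apply localization and (E) to a stationary process, run for a time equal to a small multiple of $r$. This gives:

**(Mix)** If finite sets $V_i$ are at mutual distance greater than $2r$, the joint law of their spins under $\pi$ is within $Ce^{-cr}\sum|V_i|$ of $\bigotimes\pi|_{V_i}$ in total variation. The same product approximates their joint law under $\pi_n$, provided each $V_i+\Lambda_{r+R}$ lies in a cube of side less than $n$.

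**Gradients.** For a continuous function $f$ on $\Omega^2$, let $\delta_yf$ be its largest variation when the two spins at $y$ are changed. Call $f$ *summable* if $\sum_y\delta_yf<\infty$. We regard functions on $\Omega$ as functions of the first coordinate.

The semigroup $P_tf(\sigma,\eta)=\mathbb Ef(X_t^\sigma,X_t^\eta)$ preserves summability, by (1). For summable $f$ and $k\in(\mathbb R/2\pi\mathbb Z)^d$, define
$$G_kf(\sigma,\eta)=\sum_xe^{ik\cdot x}\big[f(\tau_x\sigma^1,\tau_x\eta)-f(\tau_x\sigma^0,\tau_x\eta)\big].$$
Note that $G_ks_0=1$.

Let $\sigma\le\sigma'$ be a translation-invariant random pair. Let $\sigma_\theta$ take the value of $\sigma'$ with probability $\theta$, and that of $\sigma$ otherwise, independently at each site. Russo's formula and translation invariance give, for summable $f$ on $\Omega$,
$$\mathbb E[f(\sigma')-f(\sigma)]=\int_0^1\mathbb E\big[(\sigma'(0)-\sigma(0))\,G_0f(\sigma_\theta)\big]\,d\theta.\tag{2}$$
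This is immediate for local $f$ and extends by dominated convergence.

**The rate.** Let $\Delta_t(\sigma)\subset I_t(0)$ be the set where $X_t^{\sigma^0}$ and $X_t^{\sigma^1}$ differ, so that $G_0P_ts_0(\sigma)=\mathbb E|\Delta_t(\sigma)|$. Put
$$\gamma(t)=\sup_\sigma\mathbb E|\Delta_t(\sigma)|,\qquad p_t(x)=\mathbb P(x\in I_t(0)),\qquad a(t)=\sum_x(1+|x|)p_t(x).$$
We have $m(t)\ge e^{-Ct}$, since the origin may receive no update. Also $p_t(x)\le\min(m(t),Ce^{Ct-c|x|})$. Together with (2), this gives
$$m(t)\le\gamma(t)\le a(t)\le C(1+t)^{d+1}m(t).$$
Changing one spin at a time shows that $\gamma$ is submultiplicative. By (E), there is therefore $\alpha\in(0,\infty)$ such that
$$m(t),\ \gamma(t),\ a(t)\quad\text{are all }e^{-\alpha t+o(t)}.\tag{3}$$

## 3. The transfer operator

Let $\mathcal X=\{(\sigma,\eta)\in\Omega^2:\sigma(0)=0\}$. Since $G_kf$ ignores $\sigma(0)$, we regard it as a function on $\mathcal X$. Let $\mathcal B$ be the Banach algebra of continuous complex functions on $\mathcal X$ with finite norm
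$$\|g\|=\|g\|_\infty+[g],\qquad[g]=\sum_y(1+|y|)\,\delta_yg.$$
Its unit ball is compact in the sup norm, by Arzelà–Ascoli. Let $\mathcal B_1$ be the closed subspace of functions that do not depend on $\eta$.

Attach independent uniform labels $U_y$ to the sites. For $x\in\Delta_t(\sigma)$, let $\xi_x$ equal $X_t^{\sigma^1}$ on $\{y:U_y<U_x\}$ and $X_t^{\sigma^0}$ elsewhere. Define
$$S_t^xg(\sigma,\eta)=\mathbb E\big[1\{x\in\Delta_t(\sigma)\}\,g(\tau_x\xi_x,\tau_xX_t^\eta)\big],\qquad S_{t,k}=\sum_xe^{ik\cdot x}S_t^x.$$
These operators preserve continuity, since cones are finite. They also preserve independence of $\eta$.

Pass from $X_t^{\sigma^0}$ to $X_t^{\sigma^1}$ by raising the spins of $\Delta_t(\sigma)$ in the order of their labels. Raising the spin at $x$ changes the formal sum $\sum_ze^{ik\cdot z}f\circ\tau_z$ by $e^{ik\cdot x}G_kf(\tau_x\xi_x,\tau_xX_t^\eta)$. Hence, for summable $f$,
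$$G_kP_tf=S_{t,k}G_kf.\tag{4}$$

**Lemma 4.** *We have $\|S_t^xg\|_\infty\le p_t(x)\|g\|_\infty$ and*
$$[S_t^xg]\le(1+|x|)\,p_t(x)\,a(t)\,[g]+C_te^{-c|x|}\|g\|_\infty.$$
*Consequently $k\mapsto S_{t,k}$ is analytic in operator norm, and*
$$\|S_{t,k}g\|\le a(t)^2\|g\|+C_t\|g\|_\infty.\tag{5}$$

*Proof.* The first bound is clear. For the second, consider two points of $\mathcal X$ that differ only at $y$, and let $r=|y|$.

Suppose $r>10R$. For $v\in\{0,y\}$, let $E_v$ be the event that $K_t(v)\subset v+\Lambda_{r/10}$ and that every site of $v+\Lambda_{r/10}$ has its backward cone inside $v+\Lambda_{r/5}$. The clocks in $v+\Lambda_{r/5}$ determine $E_v$, and on $E_v$ they determine $I_t(v)$. The two boxes are disjoint. If $r\le10R$, take $E_v$ to be empty. In both cases $\mathbb P(E_v^c)\le C_te^{-cr}$.

On $E_0\cap E_y$ the two inputs produce the same set $\Delta_t$, and the two arguments of $g$ differ only on $I_t(y)-x$. By independence,
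$$\delta_yS_t^xg\le\sum_zp_t(x)\,p_t(z-y)\,\delta_{z-x}g+2\|g\|_\infty\,\mathbb P\big(x\in K_t(0),\,(E_0\cap E_y)^c\big).$$
The last probability is at most $C_te^{-c|x|-c|y|}$, by Cauchy–Schwarz. Multiply by
$$1+|y|\le(1+|x|)(1+|z-y|)(1+|z-x|)$$
and sum over $y$. Summing the result over $x$ gives (5). Analyticity follows because the operator norm of $S_t^x$ decays exponentially in $|x|$. ∎

We use Hennion's theorem [He] in the following form. Suppose that the unit ball of a Banach space is compact in a weaker norm $\|\cdot\|_\infty$, that $S$ is bounded in both norms, and that $\|Sg\|\le b\|g\|+C\|g\|_\infty$. Then, for every $b'>b$, the spectrum of $S$ in $\{|z|\ge b'\}$ consists of finitely many eigenvalues of finite algebraic multiplicity.

By (3), we can fix $T$ such that $a(t)^2<e^{-\alpha t}$ for all $t\ge T$. Put
$$\mu=e^{-\alpha T},\qquad S_k=S_{T,k}.$$
Hennion's theorem applies to $S_k$, on $\mathcal B$ and on $\mathcal B_1$, with $b<\mu$. By (4), $\|S_0^j1\|_\infty=\gamma(jT)$. Since $|S_k^jg|\le\|g\|_\infty S_0^j1$, all eigenvalues have modulus at most $\mu$. So the spectral radius of $S_k$ is at most $\mu$.

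**Proposition 5.** *There is a strictly positive $\phi\in\mathcal B_1$ with $S_0\phi=\mu\phi$. The operators $\mu^{-j}S_0^j$ converge exponentially fast in norm to a projection $\Pi$ on $\mathcal B$, with $\Pi\mathcal B_1=\mathbb C\phi$ and $\Pi1>0$. For every local $f$ on $\Omega^2$,*
$$\|e^{\alpha t}G_0P_tf-\Pi G_0f\|_\infty\le C_fe^{-ct}.\tag{6}$$

*Proof.* For $z>\mu$ let $g_z=(z-S_0)^{-1}1=\sum_jz^{-j-1}S_0^j1\ge1/z$. Then
$$S_0g_z=zg_z-1\le(z-1/\|g_z\|_\infty)\,g_z.$$
Iterating and using (3) gives $\|g_z\|_\infty\ge1/(z-\mu)$. So $z\mapsto g_z\in\mathcal B_1$ has a pole at $\mu$. Its leading Laurent coefficient $\phi$ is a nonzero, nonnegative eigenfunction.

On $\mathcal B_1$, the kernel of $S_0$ has full support from every $\sigma$. Indeed, on the event in (I) we have $0\in\Delta_T(\sigma)$, and a suitable ordering of the labels gives $\xi_0=\zeta^0$ on $\Lambda_r$. Hence $\phi>0$ everywhere, and $1/\phi\in\mathcal B_1$.

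The operator $Qg=S_0(\phi g)/(\mu\phi)$ is Markov. Every point of $\mathcal X$ lies in the support of its own transition kernel, because any finite box may receive no update. Suppose $Qg=\omega g$ with $|\omega|=1$ and $g\neq0$, and let $|g|$ be maximal at $z\in\mathcal X$. Then $g=\omega g(z)$ on the support of $Q(z,\cdot)$, so $\omega=1$. If $g\in\mathcal B_1$, full support shows that $g$ is constant.

There is no Jordan block at $1$, since $Q$ contracts the sup norm. This proves convergence to $\Pi$ and identifies $\Pi\mathcal B_1$. Positivity gives $\Pi1\ge\phi/\|\phi\|_\infty$.

Finally, write $t=jT+u$ with $0\le u<T$. By (4), $e^{\alpha t}G_0P_tf$ is within $C_fe^{-ct}$ of the $T$-periodic function $\Psi(t)=e^{\alpha u}S_{u,0}\Pi G_0f$. The whole argument also applies with any $T'\ge T$ in place of $T$. Thus $\Psi(t+T')-\Psi(t)\to0$ for every $T'\ge T$. Being periodic, $\Psi$ is constant, and it equals $\Psi(0)=\Pi G_0f$. ∎

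## 4. Proof of Theorem 1

**Part (a).** Apply (2) and (6) to $P_ts_0$, with the pairs $(\mathbf0,\mathbf1)$, $(\xi,\mathbf1)$ and $(\mathbf0,\xi)$, where $\xi\sim\pi$. The constant $A$ is positive because $\Pi1>0$.

Next let $f(\sigma,\eta)$ be the indicator that the disagreement set of $\sigma$ and $\eta$ in $\Lambda_L$ equals a given nonempty set $\zeta$. This function vanishes on the diagonal. Applying (2) and (6) to $P_tf(\cdot,\mathbf0)$ shows that
$$\lim_{t\to\infty}e^{\alpha t}\,\mathbb P(D_t\cap\Lambda_L=\zeta)\quad\text{exists}.\tag{7}$$

**Two-point bounds.** We claim that
$$\mathbb P(0,y\in D_t)\le Ce^{-\alpha t-c\min(|y|,t)},\qquad\mathbb P(0,y\in D_t)\le m(t)^2+Ce^{Ct-c|y|}.\tag{8}$$
The second bound is localization.

For the first, take $y\ne0$ and $u=\min(t,c_0|y|)$. Using only the clocks in $(t-u,t]$, define the backward cones $K,K'$ of $0,y$ and the disagreement set $D'\supset D_t$. Let $E=\{K\subset\Lambda_{|y|/3}\}$ and $E'=\{K'\subset y+\Lambda_{|y|/3}\}$.

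The events $E\cap\{0\in D_t\}$ and $E'\cap\{y\in D'\}$ are independent. Also, $0\in D_t$ forces $K$ to meet $D_{t-u}$, which is independent of the later clocks. Therefore
$$\mathbb P(0,y\in D_t)\le m(t)m(u)+m(t-u)\,\mathbb E\big[|K|;(E\cap E')^c\big]\le Ce^{-\alpha t}\big(e^{-\alpha u}+e^{Cu-c|y|}\big).$$
Taking $c_0$ small proves (8). Summing (8) gives
$$e^{\alpha t}\sum_{L<|y|\le L'}\mathbb P(0,y\in D_t)\le C\big(e^{-cL}+e^{-ct}+(L')^de^{-\alpha t}\big).\tag{9}$$

**Part (b).** Call $x$ an *anchor* of shape $\zeta\in\mathcal Z$ if $(D_t-x)\cap\Lambda_{t^2}=\zeta$. By (7) and (9), the measures
$$\zeta\mapsto e^{\alpha t}\,\mathbb P(0\text{ is an anchor of shape }\zeta)$$
are Cauchy in $\ell^1(\mathcal Z)$ as $t\to\infty$.

Their limit is nonzero. Indeed, for a large fixed $L$, (9) shows that with probability at least $m(t)/2$ we have $0\in D_t$ and $D_t\cap\Lambda_{2t^2}\subset\Lambda_L$. On this event $\Lambda_L$ contains an anchor. Write the limit as $\rho\nu$.

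Let $V$ be a box of volume $O(e^{\alpha t})$. Delete from $D_t$ the sites whose backward cones have radius greater than $t^2$. This changes the anchors in $V$ with probability $O(e^{-ct^2})$. After the deletion, the indicator of an anchor $(x,\zeta)$ is independent of all those at distance greater than $4t^2$.

The Chen–Stein theorem [AGG, Theorem 2] now bounds the total variation distance between these indicators and independent Poisson variables with the same means by $C(b_1+b_2)$. Here $b_1$ sums the products of the means over pairs within distance $4t^2$, and $b_2$ sums the joint probabilities over distinct such pairs. Distinct anchors are more than $t^2$ apart. So (8) gives
$$b_1\le Ct^{2d}e^{-\alpha t},\qquad b_2\le Ct^{2d}e^{-ct}.$$
Thus the rescaled anchors converge to the stated Poisson process.

By (9), with probability tending to one, no point of $D_t\cap V$ has another point of $D_t$ at a distance in
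$$\big(\min(L_t,t^2),\ 3\max(L_t,t^2)\big].$$
On this event the cluster of each $x\in D_t\cap V$ is $D_t\cap(x+\Lambda_{t^2})$. So the anchors in $V$ are exactly the first points of clusters, with the same shapes. This proves (b).

**Part (c).** Take $t=(\log N+w)/\alpha$ and let $V$ be the whole torus. By localization the same estimates apply. The number of anchors converges to a Poisson variable of mean $\rho e^{-w}$. With probability tending to one, $D_t$ is empty exactly when there is no anchor. This gives the limit law.

For the moments, let $t_1=4\alpha^{-1}\log N$. For $t\le t_1$, part (a), (8) and localization give
$$\mathbb E|D_t|\asymp Ne^{-\alpha t},\qquad\operatorname{Var}|D_t|\le CNe^{-\alpha t}.$$
Hence $\mathbb P(\mathcal T_n>t)\le CNe^{-\alpha t}$ and $\mathbb P(\mathcal T_n\le t)\le Ce^{\alpha t}/N$. For $t>t_1$ and large $N$, restarting gives
$$\mathbb P(\mathcal T_n>t)\le\mathbb P(\mathcal T_n>t_1)^{\lfloor t/t_1\rfloor}\le e^{-\alpha t/4}.$$
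So $\alpha\mathcal T_n-\log N$ has uniformly exponential tails. ∎

The conjecture in [CEGW] concerns the number $\mathcal T_n'$ of heat-bath updates until coupling. The same limit holds for it, since $\mathbb E(\mathcal T_n-\mathcal T_n'/N)^2=\mathbb E\mathcal T_n/N\to0$.

## 5. Proof of Theorem 2

From now on the system is the stochastic Ising model, and $S_k$ acts on $\mathcal B_1$.

By Proposition 5 and analytic perturbation of a simple isolated eigenvalue [K], there is a small ball $\mathcal U$ around $0$ on which
$$S_k^j=\mu(k)^j\Pi_k+O(\mu_1^j),\qquad\mu_1<\inf_{\mathcal U}|\mu(k)|.\tag{10}$$
Here $\mu(k)$ and the rank-one projections $\Pi_k$ are analytic, and $\mu(0)=\mu$.

**Step 1: nonzero momenta decay faster.** Write
$$Q_kg(\sigma)=\frac{S_k(\phi g)(\sigma)}{\mu\phi(\sigma)}=\mathbb E_\sigma\big[e^{ik\cdot Y}g(\sigma')\big],$$
where the probability law of the displacement $Y$ and the new state $\sigma'$ does not depend on $k$. For every $r\geq1$ and $y\in\{0,e_1,\dots,e_d\}$,
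$$\inf_\sigma\mathbb P_\sigma(Y=y,\ \sigma'=0\text{ on }\Lambda_r)>0.\tag{11}$$
For $y=e_i$, first set the neighbours of $y$ other than the origin to $0$. Then update $y$ so that it copies the origin, which is possible because $\beta>0$. Finally set all other sites of $y+\Lambda_r$ to $0$. For $y=0$, only the last step is needed.

Suppose $Q_kg=\omega g$ and $\|g\|_\infty=|g(\sigma)|=1$. Let $W,W'$ be independent copies of $e^{ik\cdot Y}g(\sigma')$ under $\mathbb P_\sigma$. Then
$$\mathbb E|W-W'|^2\le2(1-|\omega|^2).\tag{12}$$
If $|\omega|=1$, then $W$ is a constant of modulus one. By (11) and continuity of $g$, this constant equals both $g(\mathbf0)$ and $e^{ik_i}g(\mathbf0)$, for every $i$. Hence $k=0$.

So $S_k$ has spectral radius less than $\mu$ for $k\ne0$. By compactness, for any choice of $\mathcal U$ there is $\mu_2\in(\mu_1,\mu)$ with
$$\|S_k^j\|\le C\mu_2^j\qquad(k\notin\mathcal U).\tag{13}$$

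For small $k$, take $g$ to be $\Pi_k\phi/\phi$ divided by its sup norm. Then $\omega=\mu(k)/\mu$ and $\|g-1\|\le C|k|$. Choose $i$ with $|k_i|=|k|$. If $W$ and $W'$ arise from the events in (11) with $y=0$ and $y=e_i$, then
$$|W-W'|\ge|1-e^{ik_i}|\,|g(\mathbf0)|-2[g]/r\ge|k|/4$$
for a large fixed $r$. By (12), after shrinking $\mathcal U$,
$$|\mu(k)|\le\mu\,(1-c|k|^2).\tag{14}$$

**Step 2: spectral measures.** Let $\nabla_xf$ be the increment of $f$ when the spin at $x$ is raised from $0$ to $1$, and put $q=p(1-p)$. The Dirichlet form is
$$\langle g,Hf\rangle=\sum_x\pi\big[(q\circ\tau_x)\,\overline{\nabla_xg}\,\nabla_xf\big].$$
For local $f,g$, translation invariance and (4) give
$$\sum_xe^{ik\cdot x}\langle g,HP_{jT}(f\circ\tau_x)\rangle=\pi\big[q\,\overline{G_kg}\;S_k^jG_kf\big].\tag{15}$$
The left side is a Hermitian form in $(g,f)$. For $k\in\mathcal U$ it equals $\mu(k)^jb_k(g,f)+O(\mu_1^j)$, where
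$$b_k(g,f)=\pi\big[q\,\overline{G_kg}\;\Pi_kG_kf\big].$$

Since $b_0(s_0,s_0)=\pi[q\,\Pi1]>0$, we may assume that $b_k(s_0,s_0)$ and $\mu(k)$ have positive real part on $\mathcal U$. Taking ratios of consecutive terms with $f=g=s_0$ shows that $\mu(k)$ is real. Dividing by $\mu(k)^j$ then shows that $b_k$ is Hermitian. Define
$$\alpha(k)=-\frac{\log\mu(k)}T,\qquad Z(k)=\frac{b_k(s_0,s_0)}{\alpha(k)},\qquad\hat f(k)=\frac{b_k(s_0,f)}{b_k(s_0,s_0)}.$$
By (14), $\alpha(k)\ge\alpha+c|k|^2$. Since $\Pi_k$ has rank one, $b_k(g,f)=\alpha(k)Z(k)\overline{\hat g(k)}\hat f(k)$. Also $\hat s_x(k)=e^{-ik\cdot x}$.

Integrate (15) over $k$, using (10) and (13):
$$\langle g,He^{-jTH}f\rangle=\int_{\mathcal U}\alpha(k)e^{-jT\alpha(k)}\,\overline{\hat g}\,\hat f\,Z\,dk+O(\mu_2^j).$$
The left side and the integral are the $j$th moments of two finite complex measures on $[0,1]$. Their difference has moments $O(\mu_2^j)$, so its Cauchy transform continues analytically to $|z|>\mu_2$. By Stieltjes inversion, the two measures agree on $(\mu_2,1]$.

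We also have $H\ge\alpha$ on $\mathcal H$, because $\|P_tf-\pi(f)\|_\infty\le C_fm(t)$ for local $f$. Therefore, for small $\varepsilon$ and every bounded Borel function $\Psi$ supported in $[\alpha,\alpha+\varepsilon]$,
$$\langle g,\Psi(H)f\rangle=\int_{\mathcal U}\Psi(\alpha(k))\,\overline{\hat g}\,\hat f\,Z\,dk.$$

Thus sending the projection of $f$ to the restriction of $\hat f$ defines an isometry on $\mathcal H_\varepsilon$, which turns $H$ into multiplication by $\alpha(k)$. It is onto because trigonometric polynomials are dense. Finally,
$$\operatorname{Cov}(X_0(0),X_t(x))=\int_{\alpha(k)\le\alpha+\varepsilon}e^{-ik\cdot x-t\alpha(k)}Z(k)\,dk+O(e^{-(\alpha+\varepsilon)t}),$$
and Laplace's method gives the stated asymptotics. ∎

**A consequence.** For $g\in\mathcal H$, let $\mathcal Mg(x)=\langle s_x,g\rangle$. The map $\mathcal M:\mathcal H\to\ell^2(\mathbb Z^d)$ is bounded, because the spin covariances are summable by (Mix). For $g\in\mathcal H_\varepsilon$, Parseval's identity gives $\|\mathcal Mg\|_{\ell^2}^2=\int|\hat g|^2Z^2\,dk$. Hence for every $\delta>0$ there is $\varepsilon>0$ such that
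$$\Big|\,\|\mathcal Mg\|_{\ell^2}-\sqrt{Z(0)}\,\|g\|_2\Big|\le\delta\|g\|_2+C\operatorname{dist}(g,\mathcal H_\varepsilon)\qquad(g\in\mathcal H).\tag{16}$$

## 6. Proof of Theorem 3

Let $t=\frac{\log N}{2\alpha}+w$ and $r=\lceil\log^2N\rceil$. A quantity is *negligible* if it decays faster than every power of $N$. At distance $r$, and for times up to $t$, the errors in localization and in (Mix) are negligible. All estimates below are uniform in the initial states.

The plan is to show that the initial spins in thin corridors do not matter, and that the likelihood ratio then factors over the remaining blocks. Estimate (16) gives the variance of each factor.

### 6.1 Smoothing

The following lemma takes the place of a logarithmic Sobolev inequality, so strong spatial mixing is not needed.

**Lemma 6.** *There is $C_0$ such that the following holds for each $\kappa>0$ and all large $N$. Let $\xi\sim\pi$ and $\xi'$ be random configurations on $\mathbb Z^d$, independent of the clocks, that differ at no more than $N^\kappa$ sites. Let $u=C_0\kappa\log N$. Then there is a probability density $f\le C_\kappa\log N$ with*
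$$\|\mathcal L(X_u^{\xi'})-f\pi\|_{\rm TV}\le N^{-3}.$$

*Proof.* Fix $T_0\ge1$ with $\mathbb E|I_{T_0}(0)|\le1/8$, and an integer $q$ with $\kappa q(\log4-1)\ge3$. For a finite set $W$, put $\Sigma_W=\sum_{x\in W}|I_{T_0}(x)|$.

The variable $|I_{T_0}(0)|$ can be approximated in $L^q$ by bounded variables that depend on the clocks at finitely many sites. For such variables the law of large numbers holds uniformly over $W$. Hence there is $L$ such that
$$\mathbb E\Sigma_W^q\le4^{-q}|W|^q\qquad\text{whenever }|W|>L.$$
By Cauchy–Schwarz, we can then choose $b\in(0,1)$ such that, for $1\le|W|\le L$,
$$\mathbb E\big[\Sigma_W^q;\text{ some site of }W+\Lambda_1\text{ is updated before time }b\big]\le4^{-q}.$$

Let $W_j$ be the set where the two processes differ at time $jT_0$. Call $j$ *good* if $|W_j|\le L$ and no site of $W_j+\Lambda_1$ is updated during $(jT_0,jT_0+b]$. Let $J$ be the first good index. The two bounds above give
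$$\mathbb E[|W_{j+1}|^q;J>j]\le4^{-q}\,\mathbb E[|W_j|^q;J>j-1].$$
An index with $W_j=\emptyset$ is good. So, for $j_0=\lceil\kappa\log N\rceil$,
$$\mathbb P(J>j_0)\le4^{-qj_0}N^{\kappa q}\le N^{-3}.$$
Take $C_0=2T_0$, so that $u\ge(j_0+1)T_0$.

Condition on the history up to time $jT_0$, and suppose $|W_j|\le L$. Compare two events for the next $b$ units of time:

* $E$: no site of $W_j+\Lambda_1$ is updated.
* $E'$: each $x\in W_j$ is updated exactly once, by the constant function $X_{jT_0}^{\xi'}(x)$, and no other site of $W_j+\Lambda_1$ is updated.

The probability of $E'$ is at least some $c_\kappa>0$. If all other clocks are the same, the state of $X^{\xi'}$ at time $jT_0+b$ under $E$ equals that of $X^\xi$ under $E'$. Hence, for every measurable $B$ and every $j\le j_0$,
$$\mathbb P(j\text{ is good},\,X_u^{\xi'}\in B)\le c_\kappa^{-1}\,\mathbb P(X_u^\xi\in B)=c_\kappa^{-1}\pi(B).$$
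Sum over $j\le j_0$, and let $f\pi$ be the law of $X_u^{\xi'}$ conditioned on $J\le j_0$. ∎

Let $d_H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ be the squared Hellinger distance. It is subadditive over products and satisfies
$$\|P-Q\|_{\rm TV}^2\le d_H^2(P,Q)\le2\|P-Q\|_{\rm TV},\qquad d_H(f\pi,\pi)\le\|f-1\|_2.$$
For sets $V$ of diameter $O(r)$ and times $t'\in[t/3,t]$, we claim that
$$d_H^2\big(\mathcal L(X_{t'}^\sigma|_V),\,\pi|_V\big)\le N^{o(1)}e^{-2\alpha t'}.\tag{17}$$

Replace $\sigma$ outside $V+\Lambda_r$ by a sample from $\pi$, at negligible cost, and apply Lemma 6. By reversibility, the law at time $t'$ is within $N^{-3}$ of $(P_{t'-u}f)\pi$. The spectral gap gives
$$\|P_{t'-u}f-1\|_2\le C_\kappa(\log N)\,e^{-\alpha(t'-u)}.$$
Since $\kappa$ is arbitrarily small, (17) follows.

### 6.2 Small sets of initial spins do not matter

**Lemma 7.** *Fix $\theta\in(0,1)$. If two configurations $\sigma,\sigma'$ on the torus differ on a set $W$ with $|W|\le N^{1-\theta}$, then $\|\mathcal L(X_t^\sigma)-\mathcal L(X_t^{\sigma'})\|_{\rm TV}=o(1)$.*

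*Proof.* Let $u=\theta\log N/(4\alpha)$. Let $\Phi$ be the random map on configurations generated by the clocks in $(t-u,t]$, and let $D$ be its disagreement set. Outside a negligible event, $\Phi$ depends on its input only through the spins in $D+\Lambda_r$.

Split $D$ into clusters by joining points at distance at most $5r$. Fix an integer $q>4/\theta$. A cluster of diameter greater than $20qr$ contains $q$ points, at mutual distance greater than $2r$, in a ball of radius $10qr$. By localization, the probability that such points exist is at most
$$N^{1+o(1)}m(u)^q+o(1)=o(1).$$

Fix a realization of $\Phi$ outside these exceptional events. Let $V_i$ be the $r$-neighbourhoods of the clusters. They have diameter $O(r)$, and the sets $V_i+\Lambda_r$ are disjoint.

Up to negligible errors, the restrictions $X_{t-u}^\sigma|_{V_i}$ are independent, and the same holds for $\sigma'$. The two laws on $V_i$ agree unless $V_i+\Lambda_r$ meets $W$, which happens for at most $|W|$ indices. By (17), the squared total variation distance between the two joint laws is at most
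$$|W|\,N^{o(1)}e^{-2\alpha(t-u)}\le N^{-\theta/2+o(1)}.$$
Applying $\Phi$ cannot increase the distance. Averaging over $\Phi$ completes the proof. ∎

### 6.3 Factorization of the likelihood ratio

Fix $\delta\in(0,\sqrt{Z(0)}/2)$ and take $\varepsilon$ from (16). Let $\kappa>0$ be small, depending on $\varepsilon$.

Choose cubes $B_i$ in the torus, of side $\ell=\lfloor n^\kappa\rfloor$ and at mutual distance at least $10r$, that cover all but a fraction $O(r/\ell+\ell/n)$ of the sites. By Lemma 7, we may replace $\sigma$ by a sample from $\pi_n$ that has been overwritten with $\sigma$ on $\bigcup B_i$. By the Markov property of $\pi_n$, this initial law has density $F=\prod_if_i$, where
$$f_i(\zeta)=\frac{1\{\zeta=\sigma\text{ on }B_i\}}{\pi_n(\sigma\text{ on }B_i\mid\zeta\text{ off }B_i)}.$$
The function $f_i$ depends only on the spins in $B_i+\Lambda_1$. By reversibility, the density at time $t$ is $P_tF$.

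Let $B_i^+=B_i+\Lambda_{2r}$. Let $P_t^i$ be the semigroup that updates only the sites of $B_i^+$, and put $\psi_i=P_t^if_i$. We claim that
$$\Big\|P_tF-\prod_i\psi_i\Big\|_{L^1(\pi_n)}\quad\text{is negligible}.\tag{18}$$

Let $\mathsf E_x$ denote conditional expectation given all spins except the one at $x$. If $x_1,\dots,x_j$ are the successive update sites up to time $t$, then $P_tF$ is the average of $\mathsf E_{x_1}\cdots\mathsf E_{x_j}F$. The operator $\mathsf E_x$ fixes every function that does not depend on the spin at $x$.

So, if all backward cones have radius at most $r$, deleting the updates outside $\bigcup B_i^+$ does not change $\mathsf E_{x_1}\cdots\mathsf E_{x_j}F$. For every other update sequence, the functions before and after the deletion are both probability densities, so their $L^1$ distance is at most $2$. After the deletion, the average factors as $\prod\psi_i$. This proves (18).

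Each $\psi_i$ depends only on the spins in $B_i^++\Lambda_1$. Applying (Mix) to the bounded function $(1-\prod\psi_i)^+$ gives
$$\|\mathcal L(X_t^\sigma)-\pi_n\|_{\rm TV}=\mathbb E\Big(1-\prod_i\psi_i(\zeta_i)\Big)^++o(1),\tag{19}$$
where the $\zeta_i$ are independent samples from the infinite-volume measure $\pi$.

### 6.4 One block

Regard $B_i$ as a subset of $\mathbb Z^d$. Then $f_i\pi$ is the law of a $\pi$-sample overwritten with $\sigma$ on $B_i$. The proof of (18) shows that $\|P_{t'}f_i-P_{t'}^if_i\|_1$ is negligible for $t'\le t$.

Let $u=C_0\kappa\log N$. Lemma 6 provides a density, bounded by $C_\kappa\log N$, within $2N^{-3}$ of $P_uf_i$ in $L^1$. Let $\tilde f_i$ be its conditional expectation given the spins in $B_i^++\Lambda_1$. Since $P_u^if_i$ depends only on these spins,
$$\|P_uf_i-\tilde f_i\|_1\le3N^{-3}.$$

Put $g_i=P_{t-u}\tilde f_i-1\in\mathcal H$. If $\kappa$ is small enough, then for large $N$,
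$$\|\psi_i-1-g_i\|_1\le4N^{-3},\tag{20}$$
$$\|g_i\|_\infty\le C_\kappa(\log N)\,N^\kappa\,m(t-u)\le N^{-1/4},\tag{21}$$
$$\operatorname{dist}(g_i,\mathcal H_\varepsilon)\le C_\kappa(\log N)\,e^{-(\alpha+\varepsilon)(t-u)}=o(N^{-1/2}).\tag{22}$$
For (21), couple two initial states on the $O(N^\kappa)$ sites on which $\tilde f_i$ depends. For (22), use the spectral theorem.

Next we compare $\mathcal Mg_i$ with $M_\sigma1_{B_i}$. Up to an error $O(N^{-3})$, $\mathcal Mg_i(x)$ is the expected spin at $x$ at time $t$, started from $f_i\pi$, minus $\pi(s_0)$. There are three kinds of sites.

* At the $O(r\ell^{d-1})$ sites within distance $r$ of the boundary of $B_i$, both functions are $O(m(t))=O(N^{-1/2})$.
* At the other sites within distance $n$ of $B_i$, they differ by $O(N^{-3})$, by localization and (Mix).
* At distance $j>n$ from $B_i$, localization and (Mix) give $|\mathcal Mg_i(x)|=|\operatorname{Cov}_\pi(P_{t-u}s_x,\tilde f_i)|\le CNe^{-cj}$.

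Thus $\|\mathcal Mg_i-M_\sigma1_{B_i}\|_{\ell^2}^2\le Cr\ell^{d-1}/N$. There are at most $N/\ell^d$ blocks, so these errors sum to $O(r/\ell)=o(1)$. The sites outside the blocks contribute $o(1)$ to $\|M_\sigma\|_{\ell^2}^2$.

Let $v=\sum_i\|g_i\|_2^2$. By (16), (22) and Minkowski's inequality,
$$\Big|\,\|M_\sigma\|_{\ell^2}-\sqrt{Z(0)\,v}\,\Big|\le\delta\sqrt v+o(1).\tag{23}$$
Since $\|M_\sigma\|_{\ell^2}=O(1)$, for large $N$ the quantity $v$ is bounded by a constant that does not depend on $\delta$.

### 6.5 Conclusion

Both $\psi_i$ and $1+g_i$ are probability densities. By independence and (20), we may therefore replace $\prod\psi_i(\zeta_i)$ by $\prod(1+g_i(\zeta_i))$ in (19), at a cost $O(N^{-2})$.

The variables $g_i(\zeta_i)$ are independent, centred and bounded by $N^{-1/4}$. The sum of their squares has mean $v$ and variance at most $N^{-1/2}v$. Taylor expansion gives
$$\log\prod_i(1+g_i(\zeta_i))=\sum_ig_i(\zeta_i)-\frac v2+o_{\mathbb P}(1).$$
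Apply Lindeberg's theorem along any subsequence on which $v$ converges. With $\mathcal N$ a standard Gaussian, we obtain
$$\|\mathcal L(X_t^\sigma)-\pi_n\|_{\rm TV}=\mathbb E\big(1-e^{\sqrt v\,\mathcal N-v/2}\big)^++o(1)=\operatorname{erf}\big(\sqrt{v/8}\big)+o(1).$$
This holds for any sequence of initial states, hence uniformly. Combining it with (23) and letting $\delta\to0$ proves the first assertion of Theorem 3.

By monotonicity, $M_{\mathbf0}\le M_\sigma\le M_{\mathbf1}$ at every site. The two bounds are constant functions, equal to $-m_-(t)$ and $m_+(t)$ up to negligible errors. So $\|M_\sigma\|_{\ell^2}$ is maximized by a constant initial state. By Theorem 1(a), the maximum converges to $\max(A_+,A_-)\,e^{-\alpha w}$. This proves the second assertion. ∎
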